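\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gj}{\mathfrak j}
\newcommand{\tJ}{\widetilde J}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
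\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[points of small degree]
{Algebraic points of small degree on most hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a conic over $\Q$, and order its double covers of genus $g$ by
height. We prove that, apart from a proportion $g^{O(d)}2^{-g}$ of these
curves, every closed point of degree at most $d$ is pulled back from $Y$.
For $Y=\PP^1$ this extends theorems of Bhargava and of Bhargava--Gross--Wang
to points of even degree. If $Y$ has no rational point, we also prove that
in each odd genus a positive proportion of the covers have period $2$ and
index $4$. Both results come from a mean value theorem for Selmer elements,
obtained by counting on the inner forms of a Lagrangian Grassmannian.
\end{abstract}

\maketitle

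\section{Introduction}\label{sec:int}

We fix a smooth projective curve $Y$ of genus zero over $\Q$, which is either
$\PP^1$ or a plane conic without rational points. Let $g$ be a positive
integer, odd in the second case, and put $m=g+1$ and $n=2m$. In the first
case let $V$ be the space of binary forms of degree $n$. In the second let
$V$ be the space of ternary forms of degree $m$ modulo the equation of $Y$.
Then $\dim V=n+1$. We write $V(\Z)$ for the lattice coming from forms with
integer coefficients, and $V^\sst$ for the set of $f$ with $n$ distinct zeros
on $Y$. Each $f\in V^\sst$ defines a double cover
\[
C_f\colon z^2=f
\]
of $Y$ of genus $g$. Every curve over $\Q$ which is hyperelliptic over
$\bar\Q$ is of this form for some $Y$. Choose any norm on $V(\R)$ and put
\[
\cF(T)=\{f\in V(\Z)\cap V^\sst\mid \|f\|\le T\}.
\]
All densities are taken in $\cF(T)$ as $T\to\infty$.

The curve $C_f$ has infinitely many closed points of small even degree which
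are whole fibres of $C_f\to Y$. The remaining closed points are those which
have the same residue field as their image in $Y$. They are called
\emph{unexpected}. Our main result is that most curves of large genus have no
unexpected point of small degree.

\begin{thm}[Theorem \ref{main}]\label{intromain}
There is a constant $c$ depending only on $Y$ such that, for $g\ge2$ and
$1\le d\le g$,
\[
\limsup_{T\to\infty}
\frac{\#\{f\in\cF(T)\mid C_f\text{ has an unexpected point of degree}\le d\}}
{\#\cF(T)}\le g^{cd}\,2^{-g}.
\]
\end{thm}

The bound is at most $2^{-g/2}$ for $d\le g/(2c\log_2g)$. Already for $d=2$
it shows that most curves $z^2=f(s,1)$ of large genus have no quadratic
point with $s\notin\Q$, and that most double covers of a pointless conic have
no quadratic point at all.

For $Y=\PP^1$, the case $d=1$ is a theorem of Bhargava \cite{bh}, who
obtained the better bound $o(2^{-g})$. Bhargava, Gross and Wang \cite{bgw}
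showed that the proportion of curves with a point of a given odd degree tends
to zero. We know of no earlier result for even degree in this family, or for
any degree when $Y$ is pointless. For curves with a marked Weierstrass point,
Poonen and Stoll \cite{ps} treated rational points, and Gunther and Morrow
\cite{gm} gave conditional bounds in higher degree. Laga and Swaminathan
\cite{ls} proved that for $g\ge4$ a positive proportion of those curves have
no unexpected quadratic point. Their proportion is $2^{-4g^2-6g-7}$, and they
explain that making it tend to $1$ requires control of the $2$-adic logarithm
in several variables for arbitrary reduction type.

Our second result concerns a fixed genus. Recall that the index of a curve is
the least positive degree of a rational divisor, and the period is the least
positive degree of a Galois invariant divisor class.

\begin{thm}[Theorem \ref{index}]\label{introindex}
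Suppose that $Y(\Q)=\emptyset$, and let $r\ge2$ be the number of places at
which $Y$ has no point. Every $C_f$ has period $2$ and has a divisor of
degree $2$ over every completion of $\Q$. The curves $C_f$ of index $4$ have
lower density greater than $1-2^{2-r}$.
\end{thm}

Curves whose index exceeds their period have been constructed by several
authors; see \cite{cs,sh}. Theorem \ref{introindex} shows that in these
families they form a positive proportion, which is close to $1$ when $r$ is
large.

\smallskip

We deduce both theorems from a mean value theorem for $2$-Selmer elements with
prescribed local behaviour, Theorem \ref{mean}. For curves with a marked
point, such theorems were proved by Bhargava--Gross \cite{bg} and
Shankar--Wang \cite{sw} by counting self-adjoint operators. Bhargava, Shankar
and Swaminathan \cite{bss} removed the marked point by using operators which
have, in effect, a denominator of rank one. They carried out the count in
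genus one, and announced the bound $6$ for the average size of the $2$-Selmer
group of locally soluble double covers of $\PP^1$ in every genus.

We replace an operator by its graph, a point of the Lagrangian Grassmannian of
$\Q^2\otimes\Q^n$. The denominators are then absorbed into the height, and the
estimate in the cusp follows from the Bruhat decomposition. Also ${\rm PGL}_2$
acts on this variety, so that we can twist by $Y$. When $C_f$ is not locally
soluble, a Selmer element need not come from a rational point of the split
variety. Following the principle of \cite{ait}, we therefore count on all
inner forms, including those defined by quaternion algebras. For curves with
a divisor class of odd degree we also need the pairs of quadratic forms of
\cite{bh,bgw}, and we treat the two spaces together.

The passage from Selmer elements to points follows the method of \cite{ps}.
What has to be added is a bound for the number of directions modulo $2$ taken
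by the logarithm on a symmetric power of $C_f$. We obtain it by
approximating the logarithm by polynomials away from the torsion points, and
by a secant variety of a rational normal curve near them.

\smallskip

The paper is arranged as follows. Section \ref{sec:not} fixes the notation.
In Section \ref{sec:spa} we describe the two spaces and their orbits, and in
Section \ref{sec:cou} we count their rational points. Sections \ref{sec:goo}
and \ref{sec:dya} contain the local theory, at the good primes and at the
prime $2$ respectively. In Section \ref{sec:mea} we return to the global
situation and prove the mean value theorem. Theorem \ref{intromain} is proved
in Section \ref{sec:poi}. In Section \ref{sec:ind} we bound the mean size of
the Selmer group and prove Theorem \ref{introindex}.

\section{Notation}\label{sec:not}

We write $\A$ for the adeles of $\Q$ and put $[G]=G(\Q)\backslash G(\A)$ for
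an algebraic group $G$. The discriminant on $V$ is denoted by $\Delta$.
Implied constants may depend on $Y$ and $g$, except in Sections
\ref{sec:dya} and \ref{sec:poi}, where they depend only on $Y$.

Let $k$ be a field of characteristic zero and $f\in V^\sst(k)$. Let $\iota$ be
the involution of $C_f$ over $Y$. The fibres of $C_f\to Y$ define a $k$-point
$\kappa$ of the Picard scheme $\Pic_{C_f}$. We put
\[
\tJ_f=\Pic_{C_f}/\Z\kappa=J_f^0\amalg J_f^1,
\]
where $J_f=J_f^0$ is the Jacobian and $J_f^1=\Pic^1_{C_f}$. The involution
$\iota$ acts on $\tJ_f$ as $-1$. For $j\le g$, every effective divisor in the
class $j\kappa$ is a sum of fibres.

The group $\tJ_f[2]$ consists of the subsets of the zeros of $f$ modulo
complements. The even subsets form $J_f[2]$. The odd ones form a torsor, whose
class we denote by $w_f\in H^1(k,J_f[2])$. This class generates the kernel of
$H^1(k,J_f[2])\to H^1(k,\tJ_f[2])$, and its image in $H^1(k,J_f)$ is the class
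of $J_f^1$.

A \emph{$2$-covering} of $J_f^i$ is a $J_f$-torsor with a map $\varphi$ to
$J_f^i$ satisfying $\varphi(x+a)=\varphi(x)+2a$. Over $\bar k$ there is one up
to isomorphism, and its automorphism group is $J_f[2]$. A covering is
\emph{soluble} if it has a $k$-point. We identify the classes of soluble
coverings with $J_f^i(k)/2J_f(k)$, a point $y$ giving the covering
$a\mapsto y+2a$. Taking the fibre over $0$ identifies the classes of
$2$-coverings of $J_f$ with $H^1(k,J_f[2])$. A point $y\in J_f(k)$ gives $w_f$
if and only if $y\in2J_f^1(k)$.

For $k=\Q$, let $\Sel^i(f)$ be the set of classes of $2$-coverings of $J_f^i$
which are soluble over every $\Q_v$. Thus $\Sel^0(f)$ is the $2$-Selmer group
of $J_f$. We put
\[
\Sel^0_*(f)=\Sel^0(f)\setminus\{0,w_f\},\qquad \Sel^1_*(f)=\Sel^1(f).
\]

Let $\ob\colon\Pic_{C_f}(k)\to{\rm Br}(k)$ be the obstruction to representing
a class by a $k$-rational divisor. We have $\ob(\kappa)=[Y]$, the Brauer class
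of $Y$. Also $\ob(x)$ is killed by the index of $C_f$, which divides $4$, and
by $\deg x+1-g$; see \cite{li}. Hence
\begin{equation}\label{odd}
\begin{gathered}
\text{if $g$ is odd and $J_f^1(k)\ne\emptyset$, then}\\
\text{$C_f$ has a divisor of odd degree over $k$, and $Y(k)\ne\emptyset$.}
\end{gathered}
\end{equation}
For this reason we consider the case $i=1$ only when $Y=\PP^1$.

\section{The spaces of Lagrangian subspaces and of pairs of quadratic forms}
\label{sec:spa}

In this section we define, for $i=0,1$, a variety $X_i$ in a representation
$E_i$ of a group $G_i$, and an invariant map $\pi\colon X_i\to V$. We put
$X_i^\sst=\pi^{-1}(V^\sst)$. The field $k$ is any field of characteristic zero.

Assume first that $Y=\PP^1$. Let $U=\Q^2$ with its standard alternating form.
Let $W=\Q^n$, with basis $e_1,\dots,e_n$ and symmetric form
$(e_j,e_l)=\delta_{j+l,n+1}$. Then $U\otimes W$ is a symplectic space. We put
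\[
H={\rm Sp}(U\otimes W),\qquad G_0={\rm SO}(W)/\mu_2,\qquad
E_0=\textstyle\bigwedge^n(U\otimes W).
\]
Let $X_0\subset E_0$ be the variety of non-zero decomposable vectors $x$ whose
associated subspace $\Lambda_x$ is Lagrangian. It is a homogeneous space for
$H$ of dimension $1+n(n+1)/2$. We define the binary form $\pi(x)$ by
\[
\pi(x)(u)=x\wedge(u\otimes e_1)\wedge\dots\wedge(u\otimes e_n)\qquad(u\in U).
\]
Since $n$ is even, ${\rm PGL}_2\times G_0$ acts on $E_0$, and $\pi$ is
equivariant. For general $Y$ we twist $H$, $E_0$, $X_0$ and $\pi$ by the class
of $Y$ in $H^1(\Q,{\rm PGL}_2)$ and keep the same letters. This leaves $G_0$
unchanged and turns the space of binary forms into $V$.

\begin{defn}
Let $x\in X_0^\sst(\bar k)$. A maximal isotropic subspace
$M\subset W\otimes\bar k$ is \emph{adapted} to $x$ if
$\dim(\Lambda_x\cap U\otimes M)=m-1$.
\end{defn}

The next lemma is a form of the description of distinguished orbits in
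\cite{sw,wa}.

\begin{lem}\label{adapted}
Let $x\in X_0^\sst(\bar k)$ and $f=\pi(x)$.
\begin{enumerate}[\rm(1)]
\item $G_0(\bar k)$ is transitive on $\pi^{-1}(f)$, and the stabilizer of $x$
is $J_f[2]$.
\item If the form on a subspace $M\subset W\otimes\bar k$ is degenerate, then
$\dim(\Lambda_x\cap U\otimes M)<\dim M$.
\item The adapted subspaces form a torsor under $\tJ_f[2]$, and the odd
subsets interchange the two rulings of $W$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose coordinates on $U$ with $f(1,0)\ne0$. Then
$\Lambda_x=\{(\alpha y,y)\mid y\in W\otimes\bar k\}$ for a self-adjoint
operator $\alpha$, whose eigenvalues $\theta_1,\dots,\theta_n$ are the roots of
$F(s)=f(s,1)$. They are distinct, so $\alpha$ has an orthonormal eigenbasis.
The eigenline attached to a zero $u$ of $f$ is
$\{y\mid u\otimes y\in\Lambda_x\}$, which does not depend on the coordinates.
The centralizer of $\alpha$ in ${\rm O}(W)$ consists of the sign changes on
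these lines, and modulo $\pm1$ it is $\tJ_f[2]$. This gives (1).

We have $\Lambda_x\cap U\otimes M\cong\{y\in M\mid\alpha y\in M\}$. An
$\alpha$-stable subspace is a sum of eigenlines and so is non-degenerate. This
gives (2).

Let $M$ be adapted. Put $M_0=M$ and $M_{j+1}=\{y\in M_j\mid\alpha y\in M_j\}$.
Then $\alpha$ embeds $M_j/M_{j+1}$ in $M_{j-1}/M_j$, and $M_{j+1}\ne M_j$
unless $M_j=0$. Hence $M_{m-1}$ is a line $\bar ky$, and $M$ is spanned by
$y,\alpha y,\dots,\alpha^{m-1}y$. This span is isotropic if and only if
$(y,\alpha^ly)=0$ for $0\le l\le n-2$. In the eigenbasis, the condition says
that $y_j^2F'(\theta_j)$ is independent of $j$. Conversely any such $y\neq0$ is
a cyclic vector and gives an adapted subspace. The lines $\bar ky$ are permuted
simply transitively by the sign changes modulo $\pm1$, which proves (3).
\end{proof}

We fix one ruling of $W$. For $x\in X_0^\sst(k)$, the adapted subspaces in this
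ruling form a $J_f[2]$-torsor over $k$. We write $\xi(x)$ for the corresponding
$2$-covering of $J_f$. The other ruling gives $\xi(x)+w_f$.

Next let $X_1=E_1$ be the space of pairs $(A,B)$ of symmetric $n\times n$
matrices, and put
\[
G_1={\rm SL}_n/\mu_2,\qquad \pi(A,B)=(-1)^m\det(s_1A-s_2B).
\]
We quote the following from \cite{wa} and \cite[\S\S2, 4]{bgw}. The group
$G_1(\bar k)$ is transitive on the fibre over $f\in V^\sst$. For $x=(A,B)$ in
this fibre, the variety $\xi(x)$ of $g$-dimensional subspaces isotropic for $A$
and $B$ is canonically a $2$-covering of $J_f^1$. The stabilizer of $x$ is
$J_f[2]$, acting on $\xi(x)$ by translations.

From now on we drop the index $i$ from $X$, $G$ and $E$. For
$\eta\in H^1(k,G)$ we write $X^\eta,G^\eta,E^\eta$ for the twists by $\eta$.
The constructions above are equivariant, so $\pi$ and $\xi$ are defined on the
twists.

\begin{prop}\label{orbits}
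Let $f\in V^\sst(k)$. The map $x\mapsto\xi(x)$ is a bijection from
\[
\coprod_{\eta\in H^1(k,G)}G^\eta(k)\backslash\{x\in X^\eta(k)\mid\pi(x)=f\}
\]
to the set of classes of $2$-coverings of $J_f^i$. It is compatible with
extension of $k$, and the stabilizer of $x$ in $G^\eta(k)$ is $J_f[2](k)$.
\end{prop}
\begin{proof}
Over $\bar k$, the map $\xi$ is a Galois equivariant functor from the groupoid
of the action of $G$ on $\pi^{-1}(f)$ to the groupoid of $2$-coverings. Each
groupoid has one isomorphism class, and $\xi$ is bijective on automorphism
groups. So $\xi$ is an equivalence, and it induces an equivalence on objects
with descent data to $k$. On the first side such an object is a cocycle $\eta$
together with a $k$-point of $X^\eta$ over $f$.
\end{proof}

\section{Invariant measures and the counting function}\label{sec:cou}

For $T>0$ and a real point $x$, we put $T\cdot x=Tx$ if $i=0$ and
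$T\cdot x=T^{1/n}x$ if $i=1$. Then $\pi(T\cdot x)=T\pi(x)$. On adelic points
$T$ acts through the real component.

Let $df$ be the gauge form given by a basis of $V(\Z)$, and let $\omega_G$ be
an invariant gauge form on $G$. Let $\omega_X$ be a gauge form on $X$,
invariant under $H$ if $i=0$ and under translations if $i=1$. In both cases
$x\mapsto T\cdot x$ multiplies $\omega_X$ by $T^{n+1}$. The quotient of
$\omega_X$ by $\omega_G\wedge df$ is a $G$-invariant unit on $X^\sst$, so it is
a constant times a power of $\Delta$. It is homogeneous of degree zero, hence
constant. We normalize $\omega_X$ by
\begin{equation}\label{jacobian}
\omega_X=\omega_G\wedge df.
\end{equation}
These forms descend to all the twists, and we use the local and adelic measures
which they define.

The fundamental group of $G^\eta$ is $\mu_4$ or $\mu_2^2$ if $i=0$, and $\mu_2$
if $i=1$. It follows (see \cite{sa,pr}) that the map
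$H^1(\Q,G)\to\prod_vH^1(\Q_v,G)$ is injective, and that the volume of
$[G^\eta]$ is
\[
\tau_0=4\quad(i=0),\qquad \tau_1=2\quad(i=1).
\]

In the rest of this section we fix $\eta\in H^1(\Q,G)$ with
$X^\eta(\Q)\ne\emptyset$ and omit it from the notation, also for $H$. Implied
constants may depend on $\eta$. Let $\Phi\ge0$ be a continuous function of
compact support on $X(\A)$. The following is a form of the known asymptotic
formula for flag varieties \cite{fmt,wat}. We recall the proof by mixing, since
we need the constant.

\begin{prop}\label{limit}
We have
\[
\limsup_{T\to\infty}T^{-n-1}\sum_{x\in X(\Q)}\Phi(T^{-1}\cdot x)
\le\int_{X(\A)}\Phi.
\]
\end{prop}
\begin{proof}
For $i=1$ these are Riemann sums. Let $i=0$ and $x_0\in X(\Q)$. The stabilizer
of the line $\Q x_0$ in $H$ is a parabolic subgroup $\mathcal A^\times\ltimes N$.
Here $\mathcal A$ is a central simple algebra of degree $n$, acting on $x_0$ by
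the reduced norm. By the Hasse--Schilling theorem, $X(\Q)$ and $X(\A)$ are the
orbits of $x_0$ under $H(\Q)$ and $H(\A)$ if $\mathcal A$ splits over $\R$.
Otherwise each is the disjoint union of the orbits of $x_0$ and $-x_0$. So we
may assume that $\Phi$ is supported on $H(\A)x_0$.

The stabilizer of $x_0$ is $P={\rm SL}_1(\mathcal A)\ltimes N$, and both $H$ and
$P$ have Tamagawa number $1$. Put
$\Theta_T(h)=T^{-n-1}\sum_x\Phi(T^{-1}\cdot h^{-1}x)$. Let $a_T$ be the positive
real scalar in $\mathcal A\otimes\R$ with $a_T^{-1}x_0=Tx_0$. For
$\psi\in C_c([H])$, unfolding gives
\[
\int_{[H]}\Theta_T\psi
=\int_{P(\A)\backslash H(\A)}\Phi(h^{-1}x_0)\int_{[P]}\psi(pa_Th)\,dp\,dh.
\]
The map $u\mapsto a_T^{-1}ua_T$ expands $N(\R)$. By strong approximation for $H$
and the equidistribution of expanding horospheres \cite{em}, the inner integral
tends to $\int_{[H]}\psi$. Hence $\Theta_T$ tends weakly to the constant
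$\int\Phi$. Now choose $\Phi^+$, with integral close to that of $\Phi$, such
that $\Phi^+(h^{-1}x)\ge\Phi(x)$ for all $h$ near $1$. The weak convergence for
$\Phi^+$, tested on $\psi\ge0$ supported near $1$, gives the result.
\end{proof}

Fix a norm on $E(\R)$ and a lattice $\cE\subset E(\Q)$. For $i=0$, the primitive
vectors of $\cE\cap X(\Q)$ with $T/2<\|x\|\le T$ number $O(T^{n+1})$ by
Proposition \ref{limit}. Summing over dyadic ranges and over multiples, we get
\begin{equation}\label{crude}
\#\{x\in\cE\cap X(\Q)\mid\|x\|\le T\}\ll T^{n+1}\qquad\text{for all }T>0.
\end{equation}

\begin{defn}
Let $X^*$ be $X^\sst(\Q)$ if $i=1$. If $i=0$, let it be the set of
$x\in X^\sst(\Q)$ with $\xi(x)\notin\{0,w_{\pi(x)}\}$, that is, with no adapted
subspace defined over $\Q$.
\end{defn}

Let $A$ be the identity component of the real points of a maximal $\Q$-split
torus of $G$. An element $a\in A$ lifts to an operator on $\C^n$ with positive
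eigenvalues $t_1,\dots,t_n$. We put $r(a)=\max_{j,l}t_j/t_l$, and write
$\delta(a)$ for the product of the eigenvalues greater than $1$ of
${\rm Ad}(a)$.

\begin{prop}\label{cusp}
Uniformly for $a\in A$ and $T>0$,
\[
\#\{x\in\cE\cap X^*\mid\|T^{-1}\cdot a^{-1}x\|\le1\}
\ll T^{n+1}\delta(a)r(a)^{-1/2}.
\]
\end{prop}
\begin{proof}
We first consider $i=0$. Order the eigenvalues so that $t_1\ge\dots\ge t_n$.
Then $t_jt_{n+1-j}=1$, $\delta(a)=\prod_{j\le m}t_j^{2(m-j)}$ and $r(a)=t_1^2$.

Fix a maximal $\Q$-split torus of $H$ containing the lift of $A$. Among the
finitely many minimal $\Q$-parabolic subgroups containing it, choose one for
which $a$ is dominant, and let $N_0$ be its unipotent radical. By the Bruhat
decomposition, $X(\Q)$ is a finite union of cells $\Q^\times N_0(\Q)x_1$, where
$x_1$ is an eigenvector of the torus. We fix a cell which meets $X^*$. Let
$\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $a$ on $\Lambda_{x_1}$.
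Then $ax_1=\chi x_1$ with $\chi=\prod_j\lambda_j$.

Let $\Gamma$ be the stabilizer of $\cE$ in $N_0(\Q)$, a cocompact lattice in
$N_0(\R)$. For a $\Gamma$-orbit $O$ of points of $\cE$ in the cell, the formula
\[
\nu(B)=\int_{\Gamma\backslash N_0(\R)}\#\{y\in O\mid u^{-1}y\in B\}\,du
\]
defines an invariant measure on the $N_0(\R)$-orbit containing $O$. The map
$y\mapsto\chi^{-1}ay$ preserves this orbit and multiplies $\nu$ by a constant
$\jmath$. It is the determinant of $a$ on a subspace of ${\rm Sym}^2
\Lambda_{x_1}^*$, the tangent space of the Grassmannian. Hence
$\jmath\le\prod_{j\le l}\max(1,(\lambda_j\lambda_l)^{-1})$. For $u$ in a
compact set, $a^{-1}ua$ is bounded independently of $a$. So for a suitable
constant $c_1$,
\begin{align*}
\#\{y\in O\mid\|a^{-1}y\|\le T\}
&\ll\nu\{\|a^{-1}y\|\le c_1T\}=\jmath\,\nu\{\|y\|\le c_1\chi T\}\\
&\ll\jmath\,\#\{y\in O\mid\|y\|\le c_1^2\chi T\}.
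\end{align*}
We sum over $O$ and use \eqref{crude}. As
$\chi^{n+1}=\prod_{j\le l}\lambda_j\lambda_l$, the cell contributes
\begin{equation}\label{cell}
\ll T^{n+1}\prod_{j\le l}\max(1,\lambda_j\lambda_l).
\end{equation}

Take $x\in X^*$ in the cell. If $t_l>t_{l+1}$, let $W_l$ be the sum of the
eigenspaces for $t_1,\dots,t_l$. It is degenerate, and $U\otimes W_l$ is stable
under $N_0$. By Lemma \ref{adapted} (2),
\[
\#\{j\mid\lambda_j\ge t_l\}=\dim(\Lambda_x\cap U\otimes W_l)\le l-1.
\]
Hence $\lambda_j\le t_{j+1}$ for $j<n$. If $t_m>1$, then $W_m$ is maximal
isotropic and defined over $\Q$. It is not adapted to $x$, so the dimension
above is at most $m-2$ for $l=m$, and $\lambda_{m-1}\le t_{m+1}$. The last
inequality also holds if $t_m=1$. Therefore $(\lambda_j)$ is bounded termwise by
\[
(t_2,\dots,t_{m-1},\ t_m^{-1},t_m^{-1},\ t_{m-1}^{-1},\dots,t_2^{-1},\
t_1^{-1},t_1^{-1}).
\]
The product in \eqref{cell} is increasing in each $\lambda_j$, so it is at most
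\[
\prod_{j=2}^{m-1}t_j^{2(m-j)}(t_j/t_m)^2
=\delta(a)\,t_1^{-2(m-1)}\prod_{j=2}^{m-1}(t_j/t_m)^2\le\delta(a)r(a)^{-1}.
\]

Next let $i=1$; for the split form compare \cite{bh}. This time order the
eigenvalues so that $t_1\le\dots\le t_n$, and put $\lambda=T^{1/n}$. The weights
of $a$ on $E$ are the $t_jt_l$ with $j\le l$, each taken twice, and the weight
spaces are rational. So the number of lattice points in question is
\[
\ll\prod_{j\le l}\max(1,\lambda t_jt_l)^2=T^{n+1}\prod_{j\le l}b_{jl}^2,
\qquad b_{jl}=\max(1,(\lambda t_jt_l)^{-1}).
\]
Suppose that $\lambda t_jt_{n-j}$ is smaller than a suitable constant for some
$j\le m$. In an eigenbasis, both matrices of any point counted then have a zero
block of size $j\times(n-j)$ in the top left corner, and $\pi(x)$ has a square
factor. So we may assume that $\lambda t_jt_{n-j}\gg1$ for $1\le j<n$. Then
$b_{jl}\ll1$ for $j+l\ge n$, and
\[
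b_{jl}\ll\min(t_{n-l}/t_j,\ t_{n-j}/t_l)\qquad(j+l<n).
\]
Using each of these two bounds once, and $\delta(a)=\prod_{j<l}t_l/t_j$, we get
\[
\prod_{j\le l}b_{jl}^2\ll\prod_{j<l<n}\frac{t_l}{t_j}\prod_{j<m}\frac{t_{n-j}}{t_j}
\le\delta(a)\frac{t_m}{t_n}.
\]
For the pair $(1,m)$ we use instead
$b_{1m}^2\ll(t_m/t_1)^{1/2}(t_{n-1}/t_m)^{3/2}$. This multiplies the estimate by
$(t_1t_{n-1})^{1/2}/t_m$, and the result is at most $\delta(a)(t_1/t_n)^{1/2}$.
\end{proof}

\begin{thm}\label{count}
We have
\[
\limsup_{T\to\infty}T^{-n-1}\int_{[G]}\sum_{x\in X^*}
\Phi(T^{-1}\cdot\gamma^{-1}x)\,d\gamma\le\tau_i\int_{X(\A)}\Phi.
\]
\end{thm}
\begin{proof}
By reduction theory \cite{pr}, there are a closed chamber $A^+\subset A$ and a
compact set $\mathcal K\subset G(\A)$ such that
\[
\int_{[G]}\phi\ll\int_{A^+}\sup_{\gamma\in\mathcal K}\phi(a\gamma)\,
\delta(a)^{-1}da
\]
for $\phi\ge0$. As $\log r(a)$ is a norm of $\log a$, the function $r^{-1/2}$ is
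integrable on $A$. We apply Proposition \ref{cusp} with $\cE$ and the norm
chosen according to $\mathcal K\cdot{\rm supp}\,\Phi$. It shows that the
supremum over $T$ of the integrand divided by $T^{n+1}$ is integrable on $[G]$.
The theorem follows from Fatou's lemma and Proposition \ref{limit}, applied to
the translates of $\Phi$.
\end{proof}

\section{The local measures and the orbits at good primes}\label{sec:goo}

\begin{defn}
For a place $v$, let $\cZ^i_v$ be the space of pairs $(f,\xi)$ with
$f\in V^\sst(\Q_v)$ and $\xi\in J_f^i(\Q_v)/2J_f(\Q_v)$. It is a finite covering
space of $V^\sst(\Q_v)$, with some fibres possibly empty. Let $B_\infty$ be the
unit ball in $V(\R)$ and $B_p=V(\Z_p)$. We define $\mu_v$ on $\cZ^i_v$ as the
Haar measure giving $B_v$ mass $1$, times the uniform probability measure on
each non-empty fibre. For a finite set $S$ of places, $\cZ^i_S$ and $\mu_S$
denote the products over $v\in S$.
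\end{defn}

We fix a finite set of places $S_0$ containing $\infty$ and all primes up to a
large bound, at least $n$. We take it so large that for $p\notin S_0$ the
objects $Y$, $V(\Z_p)$, $X$ and $\pi$ are isomorphic over $\Z_p$ to the
untwisted ones, and $\omega_X$, $\omega_G$ are integral gauge forms. For $i=0$,
the set $X(\Z_p)$ consists of primitive vectors, and
$\#X(\F_p)=(p-1)\prod_{j=1}^n(p^j+1)$. Since $G$ is semisimple, in both cases
\begin{equation}\label{euler}
e_p:=\vol X(\Z_p)/\vol G(\Z_p)=1+O(p^{-2}).
\end{equation}

\begin{defn}
For $p\notin S_0$, we say that $f\in V(\Z_p)$ is \emph{good} at $p$ if its
reduction is not the square of a form over $\bar\F_p$.
\end{defn}

By Weil's bound a good form takes a non-zero square value modulo $p$, so
$C_f(\Q_p)\ne\emptyset$. The squares have codimension $m\ge2$ in $V$. By
Ekedahl's sieve \cite{ek}, the upper density of the $f$ which fail to be good
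at some $p\notin S$ therefore tends to $0$ as $S$ grows.

\begin{prop}\label{integral}
Let $p\notin S_0$, and let $f\in V^\sst(\Q_p)$ be good at $p$. Every class
$\xi\in J_f^i(\Q_p)/2J_f(\Q_p)$ equals $\xi(x)$ for some $x\in X(\Z_p)$ with
$\pi(x)=f$.
\end{prop}
\begin{proof}
For $i=1$ this holds for every odd $p$ and every integral $f$ with
$C_f(\Q_p)\neq\emptyset$, by \cite[\S\S6, 9]{bgw}. Let $i=0$. The construction is
similar to those in \cite{sw,bss}.

As $p>n$, we may assume that $f(1,0)$ is a unit. Put $F(s)=f(s,1)$,
$R=\Z_p[s]/(F)$ and $L=R[1/p]$, and let $\theta\in R$ be the image of $s$.
Since $C_f(\Q_p)\ne\emptyset$, the class $\xi$ comes from a rational divisor
$D=\sum n_PP$ of degree zero which avoids $z=0$ and $s=\infty$. Choose a
fractional ideal $\mathfrak a$ of $\Z_p[s,z]/(z^2-F)$, reflexive over $\Z_p[s]$,
such that $\mathfrak a[1/p]$ is the ideal of $D$. It is projective of rank two
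over $\Z_p[s]$. The module $\bigwedge^2\mathfrak a$ is free with a generator
$h(s)\,(1\wedge z)$, where $h$ is a constant multiple of
$\prod(s-s(P))^{n_P}$. Define a symmetric $\Z_p[s]$-valued form $q$ on
$\mathfrak a$ by
\[
y\wedge zy'=q(y,y')\,h(s)\,(1\wedge z).
\]

Put $I=\mathfrak a/z\mathfrak a$. Multiplication by $z$ identifies $I$ with the
annihilator of $z\mathfrak a$ for the perfect pairing $\wedge$ on
$\mathfrak a/F\mathfrak a$. So $I$ is torsion free, and $q$ induces an
isomorphism $I\cong{\rm Hom}_R(I,R)$. On $I[1/p]=L$ we have
$q(y,y')=yy'/h(\theta)$. The trace dual of $R$ is $F'(\theta)^{-1}R$, and so $I$
is unimodular for
\[
(y,y')={\rm Tr}_{L/\Q_p}\frac{yy'}{h(\theta)F'(\theta)}.
\]
With $1$ in place of $h$ this form would be split, because
$1,\theta,\dots,\theta^{m-1}$ would span an isotropic subspace. The norm of
$h(\theta)$ is a square, as $F(s(P))=z(P)^2$ and $\deg D=0$. Hence $I$ has the
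discriminant of $W$, and since $p$ is odd it is isometric to $W(\Z_p)$.
Multiplication by $\theta$ becomes an integral self-adjoint operator, whose
graph gives $x\in X(\Z_p)$ with $\pi(x)=f$.

By the proof of Lemma \ref{adapted}, the adapted subspaces correspond to the
square roots of $h(\theta)$ in $L\otimes\bar\Q_p$ up to sign. By
\cite[\S9]{psc}, this torsor is the image of $\xi$ in $H^1(\Q_p,\tJ_f[2])$. So
$\xi(x)$ is $\xi$ or $\xi+w_f$. In the second case we replace $x$ by $-\sigma x$,
where $\sigma$ is a reflection of $W(\Z_p)$. This preserves $\pi(x)$ and
interchanges the rulings.
\end{proof}

\section{Estimate of the local density at the dyadic place}\label{sec:dya}

In this section $g\ge2$ and $1\le d\le g$. The classes of effective divisors of
degree at most $d$ form a closed subvariety of $\tJ_f$. We write $\cD_f$ for its
set of $\Q_2$-points. Our aim is the following.

\begin{prop}\label{dyadic}
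There are a compact open set $\Omega\subset V(\Z_2)\cap V^\sst$ and compact sets
$\Sigma^i\subset\cZ_2^i$ with the following properties.
\begin{enumerate}[\rm(1)]
\item $V(\Z_2)\setminus\Omega$ has measure at most $g^{O(1)}2^{-g}$, and
$\mu_2(\Sigma^i)\le g^{O(d)}2^{-g}$.
\item If $f\in\Omega$, if $y\in J_f^i(\Q_2)$ has infinite order, and if
$2^ly\in\cD_f$ for some $l\ge0$, then $(f,y)\in\Sigma^i$.
\end{enumerate}
\end{prop}

We prove it after Lemma \ref{directions}. Let $K$ be the unramified quadratic
extension of $\Q_2$, with ring of integers $\cO_K$. We fix an isomorphism
$\PP^1_K\cong Y_K$, given by three binary quadratic forms over $\cO_K$ if
$Y\ne\PP^1$. Each $f\in V(\Z_2)$ then becomes a binary form of degree $n$ over
$\cO_K$.

\begin{lem}\label{disc}
There is an integer $\nu=O(g^3)$ such that $|\Delta(f)|\ge2^{-\nu}$ on
$V(\Z_2)$ outside a set of measure $2n^22^{-g}$.
\end{lem}
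\begin{proof}
The $\cO_K$-span of $V(\Z_2)$ contains $2^{O(g)}$ times every integral binary
form. The discriminant has degree $D=2n-2$ and is non-zero modulo $2$. So as a
polynomial on $V(\Z_2)$ it has a coefficient of absolute value at least
$2^{-O(g^2)}$. A polynomial of degree at most $D$ in one variable is at least
$2^{-Dg}$ times its largest coefficient in absolute value, at all points of
$\Z_2$ whose distance from the roots is at least $2^{-g}$. We apply this to the
$n+1$ variables in turn.
\end{proof}

Up to Lemma \ref{directions} we fix $f$ with $|\Delta(f)|\ge2^{-\nu}$ and drop it
from the notation. The Lie algebra $\gj=H^1(C,\cO_C)$ of $J$ is the first
cohomology of a fixed line bundle on $Y$, so it does not depend on $f$. We
extend the logarithm of $J$ to $\tJ$ by $\log x=\frac12\log2x$. Its kernel is the
torsion subgroup, and
\[
\cL=\log\tJ(\Q_2)
\]
is a lattice in $\gj$. Let $\cC$ be the double cover $z^2=f$ of $\PP^1_{\cO_K}$,
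and put $\cL_0=H^1(\cC,\cO_\cC)\subset\gj\otimes K$. This lattice is dual to the
differentials $\phi\,ds/2z$, with $\phi$ an integral binary form of degree $g-1$.
We write $|\cdot|_\cL$ and $\|\cdot\|$ for the maximum norms on $\gj\otimes\C_2$
with respect to bases of $\cL$ and of $\cL_0$.

An element $u\in4\cL_0$ is represented by a cocycle
$\tilde u=z\sum_{j=1}^gu_js^{-j}$, with $u_j\in4\cO_K$, for the standard covering
of $\PP^1$. The cocycle $e^{\tilde u}$ defines a line bundle on the formal
completion of $\cC$, hence on $\cC$. We write $\exp(u)\in J(K)$ for its class.
The map $\exp$ is a homomorphism, is analytic in $u$ and $f$, and satisfies
$\log\exp(u)=u$.

\begin{lem}\label{pieces}
There is a torsion free subgroup $J^+\subset J(K)$ containing $\exp(16\cL_0)$
with the following property. For $1\le e\le2g$, the classes in $\tJ(K)$ of the
$K$-rational effective divisors of degree at most $e$ form a union of $g^{O(e)}$
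compact pieces, such that
\begin{enumerate}[\rm(1)]
\item two points of the same piece differ by an element of $J^+$, and
\item on each piece the values of $\log$ are values of a series
\[
v_0+\sum_{j=1}^e\sum_{l\ge1}v_{jl}\frac{t_j^l}{l},\qquad
\|v_{jl}\|\le2^{O(n\nu)},
\]
at points with $t_j\in\C_2$ and $|t_j|\le1/4$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the chordal metric on $\PP^1(\C_2)$, and near each point the coordinate
$s$ or $1/s$ which is integral there. The zeros of $f$ are at least $2^{-\nu}$
apart. Let $\beta(s_0)$ be the distance from $s_0$ to the nearest zero. Consider
the following maps from the closed unit disk:
\begin{align*}
s&=\theta+\lambda t^2,& |\lambda|&=2^{-\nu-3},&&\text{for a zero $\theta$ of $f$},\\
s&=s_0+\lambda t,& |\lambda|&=\beta(s_0)/8,&&\text{for $\beta(s_0)>2^{-\nu-7}$}.
\end{align*}
The pullback of $f$ is $t^2$, respectively $1$, times a constant times a
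polynomial congruent to $1$ modulo $8$. The constant has absolute value at least
$2^{-O(n\nu)}$. So these maps lift to analytic maps to $C$, and $\phi\,ds/2z$
pulls back to a series with coefficients bounded by $2^{O(n\nu)}$. We call the
image in $C$ of $\{|t|\le1/4\}$ under such a lift a small disk. The small disks
partition $C(\C_2)$ and are permuted by ${\rm Gal}(\bar K/K)$.

Let $K'/K$ have degree $e'$. Fix a zero $\theta$ and $0\le l\le\nu+6$. The points
of $\PP^1(K')$ at distance at most $2^{-l}$ from $\theta$ are covered by
$2^{O(e')}$ balls of radius $2^{-l-6}$. If such a ball contains a point with
$\beta>2^{-l-1}$, it lies under a small disk. Hence $C(K')$ meets at most
$n(\nu+8)2^{O(e')}$ small disks. By Serre's mass formula \cite{sem}, there are
$(2e')^{O(e')}$ fields $K'\subset\bar K$ of degree $e'$.

An effective divisor is a sum of traces of points $P_j\in C(K_j)$, with
$\sum_j[K_j:K]\le e$. We define a piece by fixing the fields $K_j$ and the small
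disks containing the $P_j$. There are $g^{O(e)}$ pieces. On a piece each
conjugate of each $P_j$ stays in a fixed small disk, and integration gives (2).

Let $K''$ be a finite extension containing all these fields, over which all these
parametrizations are defined. Let $J^+$ be the group of points of $J(K)$ which
reduce to zero modulo $4$ in the N\'eron model over $K''$. It is torsion free. An
analytic map from the closed unit disk to $J_{K''}$ extends to the formal
N\'eron model \cite{bs}, so its values on $4\cO_{K''}$ are congruent modulo $4$.
This gives (1). Applied to $t\mapsto\exp(tu)$ with $u\in4\cL_0$, it gives
$\exp(16\cL_0)\subset J^+$.
\end{proof}

Each point of $\cD$ is the class of a unique effective divisor of degree at most
$d$ which contains no fibre, because $d\le g$. That divisor is therefore
rational, and so the pieces for $e=d$ cover $\cD$.

\begin{lem}\label{norms}
There is a positive integer $b\le g^{O(1)}$ such that
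$2^{-b}\|u\|\le|u|_\cL\le4\|u\|$ on $\gj\otimes\C_2$.
\end{lem}
\begin{proof}
We have $4\cL_0\subset\log\tJ(K)$, so ${\rm Tr}_{K/\Q_2}(\lambda u)\in\cL$ for
$\lambda\in\cO_K$ and $u\in4\cL_0$. As $K$ is unramified, this gives
$4\cL_0\subset\cO_K\cL$, which is the second inequality.

The curve $C_K$ has a divisor of degree $2$. So every element of $2\tJ(K)$ is the
class of a rational divisor, which we may take effective of degree $2g$. By Lemma
\ref{pieces}, the group $2\log\tJ(K)$ is covered by $g^{O(g)}$ balls of radius
$2^{O(n\nu)}$. The ball of this radius about $0$ then meets it in a subgroup of
index at most $g^{O(g)}$. Hence $\|u\|\le g^{O(g)}2^{O(n\nu)}$ for all $u\in\cL$.
\end{proof}

We regard elements of $\gj\otimes\C_2$ as linear functionals on the binary forms
of degree $g-1$. Let $\cS$ be the set of functionals which vanish on all
multiples of some non-zero form of degree $d$. It lies in the Zariski closure of
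the set of functionals $\phi\mapsto\sum_{j=1}^dc_j\phi(s_j,1)$, and it does not
depend on $f$.

\begin{lem}\label{secant}
Let $u\in4\cL_0$, and suppose that $\exp(u)$ is a difference of two points of
$\cD$. Then $\|u-u'\|\le2\|u\|^2$ for some $u'\in\cS$.
\end{lem}
\begin{proof}
We may assume $\|u\|=2^{-l}$ with $l\ge2$. Let $\mathcal M$ be the line bundle on
$\cC$ defined by $e^{\tilde u}$. As $\iota$ acts by $-1$, the hypothesis shows
that $\mathcal M(d)$ has a non-zero section. We scale it so that it is integral
and not divisible by $2$. Modulo $2^l$ the bundle $\mathcal M$ is trivial. Since
$d\le g$, the section is congruent modulo $2^l$ to a binary form $h$ of degree
$d$, which is non-zero modulo $2$.

We have $e^{\tilde u}\equiv1+\tilde u$ modulo $2^{2l-1}$. Comparing the section
on the two charts shows that $h\tilde u$ is a coboundary modulo $2^{2l-1}$. That
is, the image of $u$ under
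\[
h\colon\cL_0=H^1(\PP^1,\cO(-m))\longrightarrow H^1(\PP^1,\cO(d-m))
\]
is divisible by $2^{2l-1}$. This map is dual to multiplication by $h$ on forms of
degree $g-1-d$. So it is surjective over $\cO_K$, and its kernel lies in $\cS$.
Hence $u$ is congruent modulo $2^{2l-1}$ to an element of $\cS$.
\end{proof}

\begin{defn}
For non-zero $u\in\gj$, let $\rho(u)\in\cL/2\cL$ be the reduction of a multiple
of $u$ which is primitive in $\cL$. We put $\rho(0)=0$. For
$B\subset\gj\otimes\C_2$, let $R(B)$ be the set of $\rho(u)$, where $u\in\gj$
satisfies $|u-u'|_\cL<|u|_\cL$ for some $u'\in B$.
\end{defn}

The next argument is modelled on the count of zero patterns in \cite{rbg}.

\begin{lem}\label{hilbert}
If $B$ lies in the Zariski closure of the image of a polynomial map of degree at
most $D$ in $e$ variables, then $\#R(B)\le(gD+1)^e$.
\end{lem}
\begin{proof}
Every function on $\F_2^g$ which vanishes at $0$ is given by a homogeneous
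polynomial of degree $g$. For each element of $R(B)$, take such a polynomial for
its characteristic function and lift it to $\Z_2$. Evaluate these lifts at the
corresponding points $u'\in B$, scaled to have norm $1$. The resulting matrix
reduces to the identity, so the lifts are linearly independent on $B$. Their
pullbacks are then linearly independent polynomials of degree at most $gD$ in $e$
variables.
\end{proof}

\begin{lem}\label{directions}
The set $Z_f=\{0\}\cup R(\cS)\cup\rho(\log\cD_f)$ has at most $g^{O(d)}$
elements.
\end{lem}
\begin{proof}
Lemma \ref{hilbert} gives $\#R(\cS)\le(g^2+1)^{2d}$. Put $\epsilon=2^{-b-4}$. By
Lemmas \ref{norms} and \ref{secant}, for $u\in\gj$ we have
\begin{equation}\label{near}
\|u\|\le\epsilon,\quad\exp(u)\in\cD-\cD
\quad\Longrightarrow\quad\rho(u)\in R(\cS)\cup\{0\}.
\end{equation}
Let $\mathcal P$ be the intersection of $\cD$ with one of the $g^{O(d)}$ pieces,
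and let $x\in\mathcal P$.

Suppose that $|\log x|_\cL\ge2^{-b}\epsilon$. Truncating the series of Lemma
\ref{pieces} at a degree $g^{O(1)}$ changes its values by less than
$2^{-b}\epsilon$ in the norm $|\cdot|_\cL$. By Lemma \ref{hilbert}, such $x$ give
$g^{O(d)}$ values of $\rho(\log x)$.

Suppose that $|\log x|_\cL<2^{-b}\epsilon$. Fix a point $x_0$ of the compact set
$\mathcal P$ at which $|\log|_\cL$ is least, and put $u=\log(x-x_0)$. Then
$\|u\|\le\epsilon$. The point $x-x_0-\exp(u)$ is torsion and lies in $J^+$, so it
is zero, and \eqref{near} applies. In the sum $\log x=u+\log x_0$, neither term
has larger norm than the sum. Hence $\rho(\log x)$ is one of $\rho(u)$,
$\rho(\log x_0)$ and $\rho(u)+\rho(\log x_0)$. This gives at most $2\#R(\cS)+2$
values.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dyadic}]
We now let $f$ vary. The family of compact Lie groups $J_f(\Q_2)$ is locally
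trivial \cite[\S8]{ps}, and $J_f^1$ is smooth and proper over $V^\sst$. So on a
small ball in $V^\sst(\Q_2)$ the lattice $\cL$ is constant, and the torsion points
of $\tJ_f(\Q_2)$ are given by finitely many disjoint analytic sections
$\zeta(f)$. For each of them, the condition $\zeta(f)\in\cD_f$ is the vanishing of
some convergent power series. It therefore holds either on the whole ball or on a
closed set of measure zero. We remove these sets of measure zero.

Let $f$ be a remaining point with $|\Delta(f)|\ge2^{-\nu}$. We claim that
$\rho(\log\cD_{f'})\subset Z_f$ for all $f'$ near $f$. If not, there are
$f_j\to f$ and $x_j\in\cD_{f_j}$ with $\rho(\log x_j)\notin Z_f$, and we may
assume that $x_j\to x\in\cD_f$. If $\log x\ne0$, then
$\rho(\log x_j)=\rho(\log x)$ for large $j$, a contradiction. Otherwise
$x=\zeta(f)$ for one of the sections, and then $\zeta(f_j)\in\cD_{f_j}$. Since
$x_j-\zeta(f_j)$ tends to zero, it equals $\exp(\log x_j)$ for large $j$. Now
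\eqref{near} gives $\rho(\log x_j)\in Z_f$, again a contradiction.

By Lemma \ref{disc}, we can choose finitely many disjoint compact open sets, each
within such a neighbourhood of some $f$, whose union $\Omega$ has a complement of
measure at most $3n^22^{-g}$. Over the set attached to $f$, let $\Sigma^i$ consist
of the pairs $(f',y)$ such that $\log y$ modulo $2\cL$ lies in $Z_f$. As $J(\Q_2)$
has index at most $2$ in $\tJ(\Q_2)$, the map
$J^i(\Q_2)/2J(\Q_2)\to\cL/2\cL$ takes at least $2^{g-1}$ values, each equally
often, unless its domain is empty. So (1) follows from Lemma \ref{directions}. In
the situation of (2), the class of $\log y$ modulo $2\cL$ is either $0$ or
$\rho(\log2^ly)$, and both lie in $Z_f$.
\end{proof}

\section{The mean value theorem}\label{sec:mea}

We now combine the counting theorem with the local theory.

\begin{lem}\label{torsion}
The $f$ for which $\tJ_f(\Q)$ has non-zero torsion have density zero.
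\end{lem}
\begin{proof}
For a prime $\ell$, the covering $\tJ[\ell]\setminus\{0\}\to V^\sst$ has no
section over $\C$. Indeed, the monodromy along the loop $e^{\sqrt{-1}\vartheta}f$
is $-1$, which settles odd $\ell$. For $\ell=2$, the symmetric group fixes no
non-zero element of $\tJ[2]$. By Hilbert's irreducibility theorem
\cite[Chapter 13]{sel}, the $f$ with a rational point of order $\ell$ have density
zero. Fix a large prime $p$. If $p\nmid\Delta(f)$, the torsion of $J_f(\Q)$ embeds
in $J_f(\F_p)$, so only finitely many $\ell$ occur. The other $f$ have density
$O(1/p)$.
\end{proof}

\begin{defn}
For non-negative functions $\phi$ on the sets $\cF(T)$, we put
\[
\Av(\phi)=\inf\ \limsup_{T\to\infty}\frac1{\#\cF(T)}\sum_{f\in\cF'(T)}\phi(f),
\]
where the infimum is over all choices of $\cF'(T)\subset\cF(T)$ with
$\#\cF'(T)\sim\#\cF(T)$.
\end{defn}

The upper density of the set where $\phi\ge1$ is at most $\Av(\phi)$. By a
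diagonal argument, $\Av(\phi)\le c$ holds if for every $\epsilon>0$ the upper
limit becomes at most $c+\epsilon$ after a proportion $\epsilon$ of the $f$ is
discarded.

A form $f\in\cF(T)$ and an element $\xi\in\Sel^i(f)$ define a point $(f,\xi)_S$ of
$\cZ_S^i$. At the real place we use $f/T$ in place of $f$, which defines the same
real curve.

\begin{thm}\label{mean}
Let $S$ be a finite set of places and $\Sigma\subset\cZ_S^i$ a closed set. Then
\[
\Av\big(\#\{\xi\in\Sel^i_*(f)\mid(f,\xi)_S\in\Sigma\}\big)\le\tau_i\,\mu_S(\Sigma).
\]
\end{thm}
\begin{proof}
Let $\epsilon>0$. Enlarging $S$ and pulling back $\Sigma$ does not change the left
side and does not increase the right side. So we may assume that $S\supset S_0$,
that $\prod_{p\notin S}e_p\le1+\epsilon$, and that all but a proportion $\epsilon$
of the $f$ are good outside $S$. We discard the others, and also those in Lemma
\ref{torsion}. Discarding a further proportion $\epsilon$, we may assume that the
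image of $f$ in $\prod_{v\in S}B_v$ stays away from $\Delta=0$. Thus we may take
$\Sigma$ compact.

Each remaining pair $(f,\xi)$ corresponds by Proposition \ref{orbits} to a class
$\eta\in H^1(\Q,G)$ and a $G^\eta(\Q)$-orbit in $(X^\eta)^*$ with trivial
stabilizer. By Proposition \ref{integral}, $\eta$ is trivial outside $S$. By the
Hasse principle it is determined by its localizations in $S$. In particular only
finitely many $\eta$ occur.

Put $\Q_S=\prod_{v\in S}\Q_v$. The coverings $\xi(x)$ form a smooth proper family,
so the $x\in(X^\eta)^\sst(\Q_S)$ with $\xi(x)$ soluble form an open set. On it
$x\mapsto(\pi(x),\xi(x))$ is a submersion onto an open set
$\cZ^\eta\subset\cZ^i_S$, and its fibres are the $G^\eta(\Q_S)$-orbits. As the
local classes at $S$ vary, these images partition $\cZ_S^i$. So the $\cZ^\eta$ are
also closed, and they are disjoint for distinct $\eta$.

Choose a continuous function $\psi\ge0$ of compact support on $\cZ_S^i$, with
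$\psi\ge1$ on $\Sigma$ and $\int\psi\,d\mu_S\le\mu_S(\Sigma)+\epsilon$. Using local
sections and a partition of unity, we find a continuous function $\Phi_S\ge0$,
with compact support in the soluble set, such that on this set
\[
\int_{G^\eta(\Q_S)}\Phi_S(\gamma^{-1}x)\,d\gamma=\psi(\pi(x),\xi(x)).
\]
The quotient of $\#\big(J_f(\Q_v)/2J_f(\Q_v)\big)$ by $\#J_f[2](\Q_v)$ is $2^g$
for $v=2$, is $2^{-g}$ for $v=\infty$, and is $1$ otherwise. So the order of the
stabilizer of $x$ in $G^\eta(\Q_S)$ equals the size of the fibre of $\cZ_S^i$ over
$\pi(x)$. By \eqref{jacobian},
\[
\int\Phi_S=\vol(B_\infty)\int_{\cZ^\eta}\psi\,d\mu_S,
\]
where the volume is taken with respect to $df$.

For $p\notin S$ we identify $(G^\eta,X^\eta)$ with $(G,X)$ over $\Q_p$, integrally
for almost all $p$. Let $\Phi_p$ be the characteristic function of $X(\Z_p)$
divided by $\vol G(\Z_p)$, and put $\Phi=\Phi_S\prod_{p\notin S}\Phi_p$. If $x$
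represents one of our orbits, then Proposition \ref{integral} gives
\[
\int_{G^\eta(\A)}\Phi(T^{-1}\cdot\gamma^{-1}x)\,d\gamma\ge1.
\]
By unfolding, the number of pairs $(f,\xi)$ belonging to $\eta$ is at most the
integral in Theorem \ref{count}. By that theorem and \eqref{euler}, it is at most
\[
\Big(\tau_i(1+\epsilon)\int_{\cZ^\eta}\psi\,d\mu_S+o(1)\Big)\vol(B_\infty)T^{n+1}.
\]
We sum over $\eta$ and use $\#\cF(T)\sim\vol(B_\infty)T^{n+1}$. Letting $\epsilon$
tend to zero completes the proof.
\end{proof}

\section{Points of small degree}\label{sec:poi}

\begin{thm}\label{main}
Let $g\ge2$ and $1\le d\le g$. The $f$ for which $C_f$ has an unexpected point of
degree at most $d$ have upper density at most $g^{cd}2^{-g}$, where $c$ depends
only on $Y$.
\end{thm}
\begin{proof}
Take $\Omega$ and $\Sigma^i$ from Proposition \ref{dyadic}. By that proposition
and Lemma \ref{torsion}, it is enough to consider the $f\in\Omega$ for which
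$\tJ_f(\Q)$ is torsion free.

Let $P$ be an unexpected point of degree at most $d$. As a divisor it is not a sum
of fibres, so its class $x\in\tJ_f(\Q)$ is non-zero. By the Mordell--Weil theorem
we can write $x=2^ly$ with $y\in\tJ_f(\Q)\setminus2\tJ_f(\Q)$. Let $y\in J^i_f(\Q)$,
and let $\xi\in\Sel^i(f)$ be its class. If $i=1$, then $Y=\PP^1$ by \eqref{odd}. If
$i=0$, then $\xi$ is neither $0$ nor $w_f$, because $y$ lies in neither $2J_f(\Q)$
nor $2J^1_f(\Q)$. So in both cases $\xi\in\Sel_*^i(f)$.

Since $x\in\cD_f$, Proposition \ref{dyadic} (2) shows that the localization of
$(f,\xi)$ at $2$ lies in $\Sigma^i$. By Theorem \ref{mean} with $S=\{2\}$, the $f$
admitting such a $\xi$ have upper density at most
$\tau_i\mu_2(\Sigma^i)\le g^{O(d)}2^{-g}$.
\end{proof}

\section{The Selmer group and the index}\label{sec:ind}

In this section the genus is fixed. We apply Theorem \ref{mean} to conditions on
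the Brauer obstruction.

Let $\ob_v\colon J_f(\Q_v)\to\Q/\Z$ be the local invariant of $\ob$. By \cite{li}
(see also \cite{psc}), it is the Tate pairing with the class of $J_f^1$.
Equivalently, it factors through $J_f(\Q_v)/2J_f(\Q_v)$ and is the cup product
with $w_f$. By local duality, $\ob_v$ is zero if $J_f^1(\Q_v)\neq\emptyset$, and
otherwise takes the values $0$ and $1/2$ equally often. It is locally constant on
$\cZ_v^0$.

\begin{defn}
Let $\varrho_v$ be the proportion of the $f\in B_v$ with
$J_f^1(\Q_v)\ne\emptyset$, and put $\varrho=\prod_v\varrho_v$.
\end{defn}

By \eqref{odd}, $\varrho_v=0$ whenever $Y(\Q_v)=\emptyset$.

\begin{thm}\label{selmer}
We have $\Av(\#\Sel^0(f))\le3+3\varrho$. In particular, the bound is at most $6$
for $Y=\PP^1$, and it is $3$ if $Y$ has no rational point.
\end{thm}
\begin{proof}
Let $S\supset S_0$ and put $\varrho_S=\prod_{v\in S}\varrho_v$. The class $0$
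contributes $1$. The class $w_f$ lies in $\Sel^0(f)$ only if $J^1_f$ has points
everywhere locally, so it contributes at most $\varrho_S$. If $f$ is good outside
$S$, then $\ob_p=0$ for $p\notin S$. The reciprocity law for $\xi\cup w_f$ then
gives $\sum_{v\in S}\ob_v(\xi)=0$ for every $\xi\in\Sel^0(f)$. This condition
defines a closed subset of $\cZ_S^0$ of measure $(1+\varrho_S)/2$. By Theorem
\ref{mean}, the remaining classes contribute at most $2+2\varrho_S$. Now let $S$
grow.
\end{proof}

\begin{thm}\label{index}
Suppose that $Y$ has no point at exactly $r\ge2$ places. Every $C_f$ has period $2$
and has a divisor of degree $2$ over every $\Q_v$. The $f$ for which $C_f$ has index
$4$ have lower density greater than $1-2^{2-r}$.
\end{thm}
\begin{proof}
The class $\kappa$ is rational and $J_f^1(\Q)=\emptyset$ by \eqref{odd}. So the
period is $2$ and the index is $2$ or $4$. If $Y(\Q_v)\ne\emptyset$, a fibre is a
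divisor of degree $2$ over $\Q_v$. Otherwise there is $y\in J_f(\Q_v)$ with
$\ob_v(y)=1/2$, and $\kappa+y$ is the class of such a divisor.

Let $S$ consist of the $r$ places and one prime $p\notin S_0$. We have
$\varrho_p<1$. Indeed, if $f=pf_1$ with $f_1$ irreducible modulo $p$, then $f$ has
odd valuation at every primitive point over an extension of $\Q_p$ of odd degree,
and \eqref{odd} applies. Let $\Sigma\subset\cZ_S^0$ be the set on which
$\ob_v={\rm inv}_v[Y]$ for all $v\in S$. Then
\[
\mu_S(\Sigma)=2^{-r}(1+\varrho_p)/2<2^{-r}.
\]

Suppose that $C_f$ has a rational divisor $D$ of degree $2$. The point
$[D]-\kappa\in J_f(\Q)$ has obstruction $[Y]$, so its class $\xi\in\Sel^0(f)$ is
non-zero and satisfies $(f,\xi)_S\in\Sigma$. Also $\xi\ne w_f$, since
$w_f\notin\Sel^0(f)$. By Theorem \ref{mean}, such $f$ have upper density at most
$4\mu_S(\Sigma)<2^{2-r}$.
\end{proof}

\begin{rem}
Theorem \ref{selmer} is only an upper bound, and it allows a set of density zero to
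be discarded. Neither restriction affects Theorems \ref{main} and \ref{index}.
Removing them would require a version of Theorem \ref{count} which is uniform in
$\eta$, and a tail estimate for the orbits whose discriminant is divisible by the
square of a large prime. We expect the following.
\end{rem}

\begin{conj}
The mean of $\#\Sel^0(f)$ over $\cF(T)$ tends to $3+3\varrho$ as $T\to\infty$.
\end{conj}

\end{document}
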